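# A shape theorem at every temperature for random walks penalized by the boundary of their range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Biskup and Procaccia proved a shape theorem for a planar random walk penalized by the outer boundary of its range, in the limit $t\to\infty$ followed by $\beta\to\infty$. We remove the second limit. For every $\beta>0$, the range converges to the unique minimizer of the Dirichlet eigenvalue plus an anisotropic perimeter. The proof also covers the Berestycki–Yadin model, in which holes are penalized. In every dimension it gives the free energy and concentration near the minimizers.

## 1. Introduction

### The models

Let $d\ge2$. Let $R$ be the range up to time $t$ of the continuous-time simple random walk on $\mathbb Z^d$, started at $0$, with rate 1 per edge. In the *range model* put $S=R$. In the *hull model* let $S$ be the complement of the infinite component of $\mathbb Z^d\setminus R$. Write $\partial S$ for the set of sites of $S$ with a neighbour outside $S$. The energy is
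$$H(S)=\sum_x H_x(S),\qquad H_x(S)=\mathbf 1_{x\in S}\;w_x(\{e:x+e\notin S\}).$$
Each $w_x$ is a nondecreasing function on the subsets of $\{\pm e_1,\dots,\pm e_d\}$. It vanishes on $\emptyset$ and otherwise takes values in a fixed interval $[a,b]\subset(0,\infty)$. The field $(w_x)$ may be random, and we assume the following throughout.

- If $d=2$, it is stationary and ergodic.
- If $d\ge3$, then $w_x$ is a fixed function of $(\xi_{x+y})_{|y|\le k_0}$, for an i.i.d. field $\xi$ and some $k_0<\infty$. This includes constant weights and i.i.d. edge weights.

The Gibbs measure $\mathbb Q_{\beta,t}$ has density $e^{-\beta H(S)}/Z_{\beta,t}$ with respect to the law $\mathbf P$ of the walk.

The Biskup–Procaccia model is the hull model with $H$ a sum of edge weights. The Berestycki–Yadin model is the range model with $H=|\partial R|$.

### Previous results

Berestycki and Yadin [BY] proved, for all $\beta>0$, that the range in their model has diameter of order $(t/\beta)^{1/3}$ when $d=2$. They obtained one-sided bounds for $d\ge3$. They left the shape theorem open, and conjectured that the planar shape becomes a diamond as $\beta\to\infty$.

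Biskup and Procaccia [BP1] treated their model in $d=2$. For each $\varepsilon>0$ and all $\beta>\beta_0(\varepsilon)$, they showed that $(t/\beta)^{-1/3}S$ is with high probability within $\varepsilon$ of a translate of a set $U_0$. This set minimizes the eigenvalue plus the first-passage percolation perimeter. Their theorem does not give convergence at any fixed $\beta$. In [BP1, §1.5] they conjecture convergence for large fixed $\beta$, but doubt that the limit solves a problem of the same form. They also ask about higher dimensions and other interactions.

Related deviation estimates appear in [AS]. When the *volume* of the range is penalized, the limit is a ball [Bol, BC, DFSX]. For boundary penalties at fixed $\beta$, I know of no earlier shape theorem and no proof that the free energy exists.

### New results

For a set $E\subset\mathbb R^d$ of finite measure and finite perimeter, with reduced boundary $\partial^*E$ and outer normal $\nu_E$, put
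$$\lambda(E)=\inf\{\|\nabla u\|_2^2:\ u\in H^1(\mathbb R^d),\ \|u\|_2=1,\ u=0\text{ a.e. off }E\},$$
$$\operatorname{Per}_\tau(E)=\int_{\partial^*E}\tau(\nu_E)\,d\mathcal H^{d-1}.$$
Let $r=t^{1/(d+1)}$, $N=r^{d-1}$ and $\bar S=r^{-1}(S+[0,1)^d)$.

**Theorem 1.** Fix either model, any $d\ge2$ and any $\beta>0$. There is a deterministic, convex, positively 1-homogeneous function $\tau=\tau_\beta$ with
$$\beta a|\cdot|_\infty\le\tau\le(\beta b+C_d)|\cdot|_\infty\tag{1.1}$$
such that $\mathcal F=\lambda+\operatorname{Per}_\tau$ attains its infimum $\mathfrak f$, and the following hold for almost every $(w_x)$.

**(a)** $N^{-1}\log Z_{\beta,t}\to-\mathfrak f$ as $t\to\infty$.

**(b)** For every $\varepsilon>0$ there is $c>0$ such that, for all large $t$,
$$\mathbb Q_{\beta,t}\Big(\inf_{E:\,\mathcal F(E)=\mathfrak f}|\bar S\,\triangle\, E|>\varepsilon\Big)\le e^{-cN}.$$

**(c)** If $d=2$, the minimizer is unique up to translations and null sets, and is a bounded open convex set $U_\beta$. For every $\varepsilon>0$ there is $c>0$ such that, for all large $t$,
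$$\mathbb Q_{\beta,t}\Big(\inf_x\operatorname{dist}_{\rm Haus}(t^{-1/3}S,\;x+U_\beta)>\varepsilon\Big)\le e^{-ct^{1/3}}.$$

**Corollary 2.** In the planar Berestycki–Yadin model, $\beta^{1/3}U_\beta$ converges as $\beta\to\infty$, modulo translations, to the diamond $\{|x|_1<(\pi^2/2)^{1/3}\}$.

In the Biskup–Procaccia model, comparing (c) with [BP1] identifies their $U_0$ as $\lim_{\beta\to\infty}\beta^{1/3}U_\beta$. I do not prove uniqueness of the minimizer for $d\ge3$.

### Method

We define $\tau$ as the cost for a *single* closed walk, of freely chosen duration, to build a flat piece of boundary. The actual walk builds such a piece out of many excursions from the bulk. The main new step, Lemma 4.2, shows that this gives no advantage: the excursions can be joined along an Euler circuit at negligible cost.

Several other ideas are borrowed. Covering the reduced boundary by flat cubes comes from the Wulff construction (see [Ce]). We use De Giorgi's slicing, the dyadic proof of Gustin's boxing inequality, and concentration-compactness in the spirit of [MV]. That a boundary layer can be filled at surface-order cost was shown, by a different method, in [BY]. The Brunn–Minkowski argument for uniqueness is from [BP2].

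## 2. Preliminaries

Constants $C,c$ depend only on $d,\beta,a,b,k_0$ unless indicated. Lattice connectivity is nearest-neighbour connectivity.

The number of jumps is Poisson with mean $2dt$, and $N=o(t)$. So it equals $(2d+o(1))t$ outside an event of probability smaller than every $e^{-MN}$. It therefore suffices to treat the discrete-time walk $X_0,\dots,X_T$ for an arbitrary deterministic $T=(2d+o(1))r^{d+1}$. Our null sets will not depend on $T$. Let $\ell(B)$ be the number of times $n\le T$ with $X_n\in B$.

Write $H_B=\sum_{x\in B}H_x$. For any set $S$, put $S^*=S$ in the range model and $S^*=\partial S$ in the hull model. We use three facts.

- **(M)** If $x\in S\cap S'$ and every neighbour of $x$ in $S$ lies in $S'$, then $H_x(S')\le H_x(S)$, and $x\in S'^*$ implies $x\in S^*$.
- **(S)** The set $S$ of a walk is connected, and $S^*\subset R\subset S$. If $S'$ is finite and $S'^*\subset R\subset S'$, then $H(S)\le H(S')$. Indeed, in the hull model $\partial S\subset S'\subset S$, so (M) applies.
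- **(I)** In a lattice cube $q$, $\ |\partial S\cap q|\ge c\min(|S\cap q|,|q\setminus S|)^{1-1/d}$.

Give a finite walk $\gamma$ of length $|\gamma|$ the weight $p(\gamma)=(2d)^{-|\gamma|}$. We use the following standard estimates (see [LL]), valid for fixed $\kappa>0$ and large $k$.

- **(W1)** The $n$-step walks from $x$ to $y$ have total weight at most $Cn^{-d/2}$. Suppose $|x-y|\le k/\kappa$ and $n\in[\kappa k^2,k^2/\kappa]$ has the right parity. Then those staying within $\kappa k$ of the segment $[x,y]$ have weight at least $c_\kappa k^{-d}$.
- **(W2)** The Green function of a set of diameter at most $k/\kappa$ is at most $C_\kappa k^{2-d}$ at pairs of points at least $\kappa k$ apart.
- **(W3)** From a site in a Euclidean ball of radius $k$, the probability of reaching distance $1.1k$ from the centre before returning to the ball is at most $C/k$.

A *bundle* is a set of closed walks with a common root and a common length. Its *cost* is minus the logarithm of its total weight. To *graft* a bundle onto a walk is to insert one of its members at the walk's first visit to the root. For a given bundle, the result determines both the walk and the member. Hence weights multiply.

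Let $q(x,\rho)$ denote the $\ell^\infty$ ball of centre $x$ and radius $\rho$.

**Lemma 2.1 (filling).** Let $B\subset V\subsetneq\mathbb Z^d$, with $B$ finite and connected. Put $\delta(x)=\operatorname{dist}_\infty(x,\mathbb Z^d\setminus V)$ and $B^+=\bigcup_{x\in B}q(x,\delta(x)/2)$. For any root in $B$ there is a bundle of walks in $V$, each visiting all of $B$, with cost at most $C_d\sum_{B^+}\delta^{-3/2}$ and length at most $C_d\sum_{B^+}\delta^{1/2}$.

*Proof.* First we cover $q(x,\delta/4)$, where $\delta=\delta(x)$, from any root in that cube and without leaving $q(x,\delta/2)$. For bounded $\delta$ a single walk suffices.

For large $\delta$, the closed walks of length $2\delta^2$ in the larger cube have weight of order $\delta^{-d}$. Fix $y$ in the smaller cube. Up to time $\delta^2$, the walk killed on leaving the larger cube makes on average at least $c\delta^{2-d}$ visits to $y$. Given one visit, it makes on average at most $C\log\delta$. Applying (W1) after the first visit, we see that the closed walks through $y$ carry a fraction at least $c\delta^{2-d}/\log\delta$ of the weight.

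Concatenate $\lceil C\delta^{d-2}\log^2\delta\rceil$ such closed walks. By a union bound, those concatenations that cover the smaller cube carry at least half the weight. They form a bundle of cost at most $C\delta^{d-3/2}$ and length at most $C\delta^{d+1/2}$.

By Vitali's lemma, choose $x_j\in B$ so that the cubes $q(x_j,\delta(x_j)/20)$ are disjoint and the cubes $q(x_j,\delta(x_j)/4)$ cover $B$. The union of the latter is connected. So their bundles can be grafted successively, each after at most one back-and-forth step. The disjoint cubes lie in $B^+$, have at least $c\,\delta(x_j)^d$ sites, and $\delta\asymp\delta(x_j)$ on them. This gives both bounds. ∎

**Lemma 2.2 (small sets).** For all $\varepsilon,M>0$ there is $\theta>0$ such that, for large $r$ and all $B\subset\mathbb Z^d$,
$$\mathbf P\big(\ell(B)\ge\varepsilon T,\ |R\cap B|\le\theta r^d\big)\le e^{-MN}.$$

*Proof.* Cut time into $(2d+o(1))N$ blocks of length $\lceil r^2\rceil$. Call a block *bad* if it spends at least $\varepsilon r^2/2$ steps in $B$, discovers fewer than $r^{3/2}$ new sites of $B$, and begins when at most $\theta r^d$ sites of $B$ have been visited. On our event only $o(N)$ blocks discover $r^{3/2}$ sites of $B$. So at least $\varepsilon N$ blocks are bad.

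A bad block either visits some site more than $r^{1/4}$ times, which has probability $o(1)$, or spends $\varepsilon r^2/4$ steps in the previously visited part of $B$. Given the past, the mean number of such steps is at most
$$1+\sum_{1\le n\le \lceil r^2\rceil}\min(1,C\theta r^dn^{-d/2})\le C\theta^{1/d}r^2.$$
Thus each block is bad with conditional probability at most $q=C\theta^{1/d}/\varepsilon+o(1)$. The event has probability at most $2^{3dN}q^{\varepsilon N}$. ∎

## 3. The surface tension

Call a unit vector $\nu$ *rational* if it is a multiple of an integer vector. For each such $\nu$ fix an orthogonal basis $v_1,\dots,v_{d-1}\in\mathbb Z^d$ of $\nu^\perp$.

A *plate* is a set $A=o+\sum_i[0,n_i)v_i$ with $o\in\mathbb Z^d$ and integers $n_i\ge1$. Write $|A|$ for its area, and $A_L(o)$ for the plate with $n_i=\lceil L/|v_i|\rceil$. Put $\operatorname{cyl}A=A+\mathbb R\nu$.

The *depth* of $x$ is $(o-x)\cdot\nu$. Let $\Pi$ be the set of sites of nonnegative depth. Any two sites of $\Pi$ are joined in $\Pi$ by a lattice geodesic: take the downward steps first. Given an integer $m\ge1$, the *layer* of $A$ is the set of sites of $\operatorname{cyl}A$ with depth in $[0,m]$.

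A set $S$ is *admissible* for a closed walk $\gamma$ rooted at $o$ if:

1. $\Pi\cup\gamma\subset S\subset\Pi\cup\operatorname{cyl}A$, and $S\setminus\Pi$ is finite;
2. $\gamma$ visits the $2^{d-1}$ corners of $A$ and every site of $S^*\cap\operatorname{cyl}A$ with depth in $(-\infty,m]$.

With $\max\emptyset=0$, define $F_m(A)$ by
$$e^{-F_m(A)}=\sup_n\sum_{|\gamma|=n}p(\gamma)\max_{S\text{ admissible for }\gamma}e^{-\beta H_{\operatorname{cyl}A}(S)}.\tag{3.1}$$
Let $F_m^{k}$ be the same quantity with the supremum restricted to $n\le k$. It decreases to $F_m$ as $k\to\infty$.

For $A=A_L(o)$ with $L$ large in terms of $\nu$ and $m$,
$$\beta a|\nu|_\infty|A|\le F_m(A)\le(\beta b+C_d)|\nu|_\infty|A|.\tag{3.2}$$
To see this, choose a lattice unit vector $e$ with $e\cdot\nu=|\nu|_\infty$. The set $\partial\Pi$ has one site on each lattice line parallel to $e$. By periodicity it has $|\nu|_\infty|A|$ sites in $\operatorname{cyl}A$. Moving in direction $e$ from any of these, or from any site of $S\setminus\Pi$, we reach a site of $\partial S\cap\operatorname{cyl}A$, which $\gamma$ must visit. This proves the lower bound. It also shows that $S\setminus\Pi$ lies within distance $|\gamma|$ of $A$.

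For the upper bound take $S=\Pi$. Apply Lemma 2.1 with $V=\Pi$ and with $B$ a connected set that contains the layer and the corners and lies within $Cm$ of $A$. The cost is at most $C_d|A|\sum_{j\ge1}j^{-3/2}$.

Put $\bar\tau=\beta b+C_d+1$. With $\mathbb E$ denoting expectation over $(w_x)$, let
$$\tau_m(\nu)=\liminf_{L\to\infty}L^{1-d}\,\mathbb E F_m(A_L(0)).$$
Extend $\tau_m$ to $\mathbb Q^d$ by positive homogeneity, and put
$$\hat\tau_m(y)=\inf\Big\{\sum_j\tau_m(y_j):\ y_j\in\mathbb Q^d,\ \sum_jy_j=y\Big\}.$$
This function is subadditive, positively homogeneous over $\mathbb Q$, and satisfies (1.1). So it extends to a convex homogeneous function on $\mathbb R^d$. It is nondecreasing in $m$, and we define
$$\tau=\lim_{m\to\infty}\hat\tau_m.$$

**Lemma 3.1.** For each $\varepsilon\in(0,1)$ there is $\alpha=\alpha(\varepsilon,\bar\tau)>0$ such that the following holds almost surely. Fix $m$, a rational $\nu$, and $\kappa,M>0$. For large $L$, in every ball of radius $\kappa L$ centred within $ML^{d-1}$ of the origin, a fraction at least $\alpha$ of the sites $o$ satisfy
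$$F_m(A_L(o))\ge(\tau_m(\nu)-\varepsilon)L^{d-1}.\tag{3.3}$$

*Proof.* Let $d=2$. For two adjacent plates, graft the second walk onto the first at the common corner, and take the union of the admissible sets. By (M), this shows that $F_m$ is subadditive. By Kingman's theorem, $F_m(A_L(0))/L$ converges almost surely to a variable in $[0,\bar\tau]$ with mean $\tau_m(\nu)$. Hence, for some $L_1$, the event that (3.3) holds at $o=0$ for all $L\ge L_1$ has probability at least $\varepsilon/(4\bar\tau)$. Apply the ergodic theorem to this event on dilates of rational boxes, and approximate the balls by finite unions of such boxes.

Let $d\ge3$. Take $k$ large enough that $F=F_m^k(A_L(o))$ obeys (3.2). It depends on finitely many $\xi_y$. Fix the optimal $n$ and the optimal sets in (3.1), and let $\langle\cdot\rangle$ be the corresponding normalized average over $\gamma$. By Jensen's inequality, changing $\xi_y$ raises $F$ by at most
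$$\beta b\,\big\langle\#\{x\in\partial S\cap\operatorname{cyl}A:|x-y|\le k_0\}\big\rangle.$$
These numbers are bounded by a constant. Their sum is at most $C\beta\langle H_{\operatorname{cyl}A}\rangle\le CF$, because $\langle e^{\beta H_{\operatorname{cyl}A}}\rangle\le e^F$. Therefore
$$\sum_y\Big(\sup_{\xi_y}F-F\Big)^2\le v:=CL^{d-1}.$$
By [BLM, Theorem 6.7], this condition implies that $F<\mathbb EF-x$ has probability at most $e^{-x^2/(2v)}$. Let $k\to\infty$, and conclude by a union bound and Borel–Cantelli. ∎

## 4. Joining excursions

Fix $m\ge1$ and $\varepsilon\in(0,1)$. Choose an integer $K\ge m$, large in terms of $d$, with $K^{1-d}\log K\le\varepsilon$. Put
$$h=\frac{\varepsilon}{Km},\qquad J=\Big\lceil\frac{\bar\tau}{\beta ah}\Big\rceil.$$
The number $\eta>0$ will be small in terms of these parameters, **independently of $\nu$**. The length $L$ is large in terms of everything, including $\nu$.

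Let $Q$ be a closed cube of side $L$ and centre $c_Q$, *adapted* to a rational $\nu$: its edges are parallel to $v_1,\dots,v_{d-1},\nu$. Put $\zeta(x)=(x-c_Q)\cdot\nu$. Let $D$ be the section $Q\cap\{\zeta=0\}$, shrunk about $c_Q$ by the factor $1-2h$. Put $\varrho(x)=\operatorname{dist}(x,D)$.

A *frame* is a pair $(s,o)$ where $s\in\{100^{-j}hL:1\le j\le J\}$ and $o$ is a site within $s/4$ of
$$c_Q-\frac L2\sum_i\frac{v_i}{|v_i|}-\frac92s\nu.$$
A frame determines the plate $A=A_L(o)$, its half-space $\Pi$, and
$$\sigma=5K-\zeta(o)\in[4s,5s],\qquad I=\{\varrho\le\sigma\},\qquad O=\{\varrho<8s\},\qquad\Sigma=\partial I.$$
Here $I$ and $O$ are sets of sites. Note that $\{\varrho\le50s\}\subset Q\cap\operatorname{cyl}A$, and that the flat bottom of $I$ has depth $5K$.

An *excursion* is a walk that visits $I$, has its endpoints outside $O$, and has all other positions in $O$. Its *core* is the part from its first to its last visit to $I$. More generally, call any walk in $O$ with both endpoints in $\Sigma$ a core.

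**Lemma 4.1.** There is $C_*=C_*(d,h,J)$ with the following property. Sample an excursion with prescribed endpoints, with probability proportional to $p$. Its core equals $\omega$ with probability at most $C_*L^{-d}p(\omega)$.

*Proof.* Constants here depend on $h$ and $J$. For $x\in I$, let $\psi_z(x)$ be the weight of the walks from $z$ to $x$ whose intermediate positions lie in $O\setminus I$. If the endpoints are $z,z'$ and $\omega$ runs from $x$ to $y$, the probability is
$$\frac{\psi_z(x)\,p(\omega)\,\psi_{z'}(y)}{\sum_{x',y'\in I}\psi_z(x')\,G_O(x',y')\,\psi_{z'}(y')},$$
where $G_O$ is the Green function. By (W1), $G_O\ge cL^{2-d}$ on $I\times I$. So it suffices to show $\psi_z(x)\le CL^{1-d}\psi_z(I)$.

Decompose at the first visit $z_1$ to $\{\varrho\le6s\}$. By (W1), $\psi_{z_1}(I)\ge c$. To bound $\psi_{z_1}(x)$, reverse time. The walk from $x$ must reach $\{\varrho\ge5.5s\}$ before returning to $I$. Since $x$ lies in a ball of radius $\sigma$ centred on $D$, (W3) bounds this probability by $C/L$. By (W2), the mean number of later visits to $z_1$ before leaving $O$ is at most $CL^{2-d}$. Hence $\psi_{z_1}(x)\le CL^{1-d}$. ∎

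A connected set $S$ is *regular* for the frame if:

- **(R1)** $S$ and $\{\zeta\le0\}$ differ in at most $\eta L^d$ sites of $Q$;
- **(R2)** $|\partial S\cap\{2s\le\varrho\le10s\}|\le hL^{d-1}$;
- **(R3)** at most $hL^{d-1}$ sites of the layer of $A$ lie in $(\operatorname{cyl}D)\setminus S$.

For an ordered list $\omega=(\omega_1,\dots,\omega_n)$ of cores, put
$$\Phi(\omega)=\max\Big\{e^{-\beta H_I(S)}:\ S\text{ regular},\ S^*\cap I\subset\textstyle\bigcup_j\omega_j\subset S\Big\}.$$
Set $\Phi(\omega)=0$ instead if the cores together make more than $\sqrt\eta L^d$ visits to $\Sigma$, or have total length above $L^{d+1}$.

**Lemma 4.2 (joining).** If $\eta$ is small and $L$ is large, then for every environment, every frame and every $n\ge0$,
$$\sum_{\omega_1,\dots,\omega_n}\Phi(\omega)\prod_{j=1}^n\big(C_*L^{-d}p(\omega_j)\big)\le\exp\big(-F_m(A)+C\varepsilon L^{d-1}\big).$$
The constant $C$ does not depend on $m$, $\varepsilon$ or $\nu$.

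*Proof.* For each $\omega$ with $\Phi(\omega)>0$, fix a maximizing $S$. Note that $n\le\sqrt\eta L^d$. Call a site *low* if it lies in $\operatorname{cyl}D$ and has $\zeta\le0$.

*Step 1: covering the top and sides.* Tile $\mathbb Z^d$ by dyadic cubes of a common side in $(s/(4d),s/(2d)]$. Select those meeting the $9s$-neighbourhood of the relative boundary of $D$. There are at most $C(L/s)^{d-2}$ of them.

Consider each remaining tile that meets $\operatorname{cyl}D\cap\{3s\le\zeta\le9s\}$. By (R1), $S$ has density below $2^{-d-1}$ in it when $\eta$ is small. Select its maximal dyadic subcubes in which $S$ has density at least $2^{-d-1}$. They cover the part of $S$ in the tile, and $S$ has density below $1/2$ in each of them.

The selected cubes $q$ are disjoint and have sides $k_q\ge2$. By (I) and (R2),
$$\sum_qk_q^{d-1}\le ChL^{d-1}.\tag{4.1}$$
Discard the components of their union that have diameter below $s/2$. Call the remaining union $W$. We claim that
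$$\text{every site of }S\text{ with }4s-1\le\varrho\le8s\text{ is low or lies in }W.\tag{4.2}$$
Indeed, $S$ is connected and, by (R1), large. So a site that is not low starts a path in $S$ reaching distance $s/2$ from it. Stopped there, this path is covered by selected cubes, so their component was kept.

*Step 2: a small connecting network.* Rounding a grid in the rectangle $A-5K\nu$ gives a deterministic set $Y_0$ of at most $C(L/K)^{d-1}$ sites, all within $\sqrt d$ of that rectangle. Choose it so that every point of the rectangle is within $K$ of $Y_0$, and so that $Y_0$ is connected by *long links*, meaning pairs at distance at most $K$.

Let $\tilde\Sigma\supset\Sigma$ be the set of sites within $\ell^\infty$-distance 1 of the convex hypersurface $\{\varrho=\sigma\}$. It is connected, and $|\tilde\Sigma\cap q|\le Ck_q^{d-1}$ by convexity. Let $Y_1$ be the union of:

- the sets $\partial q\cup(\tilde\Sigma\cap q)$, for the cubes $q$ of $W$;
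- for each component of $W$, a lattice geodesic from a site of one of its $\partial q$ to the nearest site of $Y_0$;
- the corners of $A$ and the sites of the layer not in $S\cap I$, each joined to $Y_0$ by a path in $\Pi$ of length at most $CK$.

Within a component of $W$, the union of the $\partial q$ is connected and has at least $s/2$ sites. So the geodesics, each of length at most $Cs$, have total length at most $ChL^{d-1}$ by (4.1). They stay in $\{\varrho\le50s\}$. The part of the layer in $\operatorname{cyl}D$ lies in $I$, so by (R3) the third item concerns at most $CmhL^{d-1}$ sites. Therefore
$$|Y_1|\le C\varepsilon L^{d-1},\qquad Y_1\subset\Pi\cup\operatorname{cyl}A.$$
Each component of $\tilde\Sigma\cap q$ meets $\partial q$. Hence every component of $Y_1$ meets $Y_0$.

Call $Y_1$ together with the cubes of $W$ the *type* of $\omega$. Exploring $Y_1$ from $Y_0$ encodes it in at most $|Y_0|+2d|Y_1|$ bits. The cubes are then determined by marking, in two colours, the lowest corner of each cube and the next corner in direction $e_1$. So there are at most $e^{C\varepsilon L^{d-1}}$ types. Fix one.

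*Step 3: an Euler circuit.* By (4.2), each endpoint of a core either lies in $Y_1$ or is low. A low endpoint is within distance 1 of $A-5K\nu$. Extend the core from there to $Y_0$ by a path in $\Pi$ of length at most $CK$. The extended cores are now edges of a multigraph on $Y=Y_0\cup Y_1$.

Add a spanning tree of $Y$ made of lattice edges and long links. Working inward from its leaves, double some tree edges so that all degrees become even. Fix an Euler circuit starting at $o$. It traverses each core once, in one of its two directions.

Replace each traversal of a long link by an arbitrary walk with the same endpoints, of length $K^2$ or $K^2+1$ according to parity, that stays within $2K$ of its start. These walks lie in $\Pi$ and have total weight at least $cK^{-d}$. Call the resulting closed walks the *tours* of $\omega$. Their total weight is at least
$$e^{-CKn-C\varepsilon L^{d-1}}\prod_jp(\omega_j).\tag{4.3}$$

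Finally, graft onto the tours, for each cube $q$ of $W$, the bundle of Lemma 2.1 with $B=V=q$, rooted at the lowest corner. These bundles depend only on the type. By (4.1), their total cost is at most $C\varepsilon L^{d-1}$. The resulting walks $\gamma$ visit all of $W\cup Y_1$ and have length at most $L^{d+2}$.

*Step 4: the energy.* Put
$$S'=\Pi\cup(S\cap I)\cup W\cup Y_1.$$
Low sites outside $I$ lie in $\Pi$, so (4.2) gives $S\cap O\subset S'$. Hence $\gamma\subset S'$, and (M) applies at every site of $S\cap I$.

A site of $S'\cap\operatorname{cyl}A$ of depth at most $m$ lies in $S\cap I$ or in $W\cup Y_1$. In the first case, if it belongs to $S'^*$ then it belongs to $S^*\cap I$, and a core visits it. In the second case $\gamma$ visits it. Thus $S'$ is admissible for $\gamma$. Since $\partial S'\cap W\subset Y_1$, the same dichotomy gives
$$H_{\operatorname{cyl}A}(S')\le H_I(S)+b|Y_1|.\tag{4.4}$$

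*Step 5: the multiplicity.* Given the type, $\gamma$ determines its tour. A tour has at most $G=\lceil CK^2(n+L^{d-1})\rceil$ steps outside the cores. So it visits $\Sigma$ at most $V=CK^2\sqrt\eta L^d$ times.

To recover the list $\omega$ from the tour, it suffices to specify three things for each $j$:

- the time at which the traversal of $\omega_j$ starts, which is a visit to $\Sigma$;
- whether $\omega_j$ is traversed forwards, is traversed backwards, or has length zero;
- if its length is positive, the time from its end to the next start of a core of positive length, or to the end of the tour.

The last numbers sum to at most $G$. So the number of lists giving one tour is at most
$$(3V)^n\binom{G+n}{n}\le\big(CK^2V/\varepsilon\big)^ne^{C\varepsilon L^{d-1}}.$$
Here we used $\binom{G+n}n\le u^{-n}(1+u)^{G+n}$ with $u=\varepsilon/K^2$.

Combine this with (4.3) and (4.4), and sum over the types and the lengths of $\gamma$. We obtain
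$$\sum_\omega\Phi(\omega)\prod_jp(\omega_j)\le\big(C_{K,\varepsilon}\sqrt\eta\,L^d\big)^n\,e^{-F_m(A)+C\varepsilon L^{d-1}}.$$
Choose $\eta$ so that $C_*C_{K,\varepsilon}\sqrt\eta\le1$. ∎

**Lemma 4.3 (choice of frame).** Let $\eta$ be small, let the environment satisfy Lemma 3.1, and let $L\to\infty$ with $|c_Q|=O(L^{d-1})$. Suppose a walk satisfies (R1), $\ell(Q)\le\eta L^{d+1}$ and $\beta a|\partial S\cap Q|\le\bar\tau L^{d-1}$. Then there is a frame for which $S$ is regular, $\ell(\Sigma)\le\sqrt\eta L^d$, and (3.3) holds.

*Proof.* The $J$ shells in (R2) are disjoint, so some $s$ satisfies (R2). Choose $o$ uniformly in its ball. A given site lies in the layer with probability at most $Cm/s$, and in $\Sigma$ with probability at most $C/s$. By Markov's inequality, (R3) or the bound on $\ell(\Sigma)$ fails with probability at most
$$C(m\eta/h+\sqrt\eta)\,L/s.$$
Since $L/s\le100^J/h$, this is less than $\alpha$ for small $\eta$. ∎

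## 5. The upper bound

For a set $\mathcal B$ of $T$-step walks, let $Z(\mathcal B)=\mathbf E[e^{-\beta H(S)};\mathcal B]$. Associate with each walk the measures
$$\mu=\frac1{T+1}\sum_{n\le T}\delta_{X_n/r},\qquad\pi=\frac1N\sum_{x\in\partial S}\delta_{x/r}.$$

**Proposition 5.1.** Let the environment satisfy Lemma 3.1. Suppose that $Z(\mathcal B_r)\ge e^{-(\mathfrak g+o(1))N}$ along a sequence $r\to\infty$, where $\mathfrak g<\infty$. Along a subsequence there are walks in $\mathcal B_r$, with sets $\bar S_r$ and measures $\pi_r$, points $x_r$, and a set $E$ of finite measure and perimeter, such that:

- $\bar S_r-x_r\to E$ in $L^1_{\rm loc}$;
- for every $\kappa>0$ there is a compact set $\Gamma$ in the $\kappa$-neighbourhood of $\partial^*E$ with
$$\mathcal F(E)+\beta a\limsup_r\pi_r\big((x_r+\Gamma)^c\big)\le\mathfrak g+\kappa.\tag{5.1}$$

*Proof. Step 1: fixing the macroscopic picture.* We may discard the walks with $|\partial S|>MN$, where $M=(\mathfrak g+1)/(\beta a)$. The others have $|S|=O(r^d)$ and $S\subset[-MN,MN]^d$.

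Tile $\mathbb Z^d$ by cells of side $k=\lceil r^{3/4}\rceil$. Classify walks by the numbers $|S\cap q|$, $|\partial S\cap q|$ and $\ell(q)$ for all cells $q$. If $q$ meets $S$, its threefold enlargement is half filled by $S$, or contains all of $S$, or contains $ck^{1/2}$ sites of $\partial S$. This follows from connectedness and (I). So $S$ meets
$$O(r^{d/4}+Nk^{-1/2})=o(N/\log r)$$
cells, and there are $e^{o(N)}$ classes. We may therefore assume that $\mathcal B_r$ lies in one class.

By (I), the sets $S$ of two walks in a class differ in $O(kN)=o(r^d)$ sites. Their measures $\mu$ and $\pi$ agree up to moving mass by $o(1)$. Fix any representative of $\mathcal B_r$. The limits below then hold uniformly over $\mathcal B_r$.

*Step 2: compactness.* Order the unit cubes of $\mathbb R^d$ by decreasing measure of their intersection with $\bar S_r$. By relative isoperimetry, the $(1-1/d)$-th powers of these measures have bounded sum. So the tails of the sum of the measures are uniformly small.

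Group the cubes that stay at bounded mutual distance, and use BV compactness. Along a subsequence we get at most countably many mutually diverging centres $x_r^j$ with
$$\bar S_r-x^j_r\to E^j\ \text{ in }L^1_{\rm loc},\qquad |E^j|>0,\qquad\sum_j|E^j|=\lim|\bar S_r|.$$
Necessarily $|x_r^j|=O(r^{d-2})$. We may also assume that $\mu(x_r^j+\cdot)\to\mu^j$ vaguely.

Since $Z\le\mathbf P$, Lemma 2.2 shows that if $\bar S_r$ has small measure in a deterministic region, then some walk of $\mathcal B_r$ gives that region small $\mu$-mass. Apply this to the complement of finitely many large balls around the centres. Apply it also to small neighbourhoods of compact subsets of $(E^j)^c$, shifted by $x_r^j$. We find that $\sum_j\mu^j(\mathbb R^d)=1$ and that $\mu^j$ is concentrated on $E^j$.

*Step 3: the eigenvalue.* Take finitely many $f^j\in C_c^\infty$, and put
$$f_r=\sum_jf^j(\cdot-x_r^j),\qquad g_r=-\Delta f_r-|\nabla f_r|^2.$$
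The product $\prod_{n<T}e^{f_r(X_{n+1}/r)}/\mathbf E[e^{f_r(X_{n+1}/r)}\mid X_n]$ has mean one. Taylor expansion gives
$$\mathbf E\exp\Big(N\int g_r\,d\mu\Big)\le e^{o(N)}.\tag{5.2}$$

We use the Donsker–Varadhan formula [DV]: for a finite measure $\mu'$, the supremum of $\int(-\Delta f-|\nabla f|^2)\,d\mu'$ over $f\in C_c^\infty$ equals $\|\nabla u\|_2^2$ if $\mu'=u^2dx$ with $0\le u\in H^1$, and is infinite otherwise. With (5.2) it gives
$$\mu^j=u_j^2\,dx,\qquad\mathcal I:=\sum_j\|\nabla u_j\|_2^2\le\mathfrak g.$$
Since $\sum_j\|u_j\|_2^2=1$, some $j$ has $\lambda(E^j)\le\mathcal I$. Write $E,u,x_r$ for the objects with this index.

Fix $m$ and $\varepsilon$, and take $\eta$ from Section 4. Fix the $f^j$ so that $\int g_r\,d\mu\ge\mathcal I-\varepsilon$ on $\mathcal B_r$ for large $r$. Put $\varepsilon'=\varepsilon/(1+\sup_r\|g_r\|_\infty)$. From now on $C$ may depend on $E$, but not on $m$ or $\varepsilon$.

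*Step 4: covering the boundary.* For any integrable function $g$, we have $\int_{B(x,\delta)}|g|=o(\delta^{d-1})$ at $\mathcal H^{d-1}$-almost every $x$ [EG, §2.4]. For $x\in\partial^*E$ and small $\delta$, the function $u$ vanishes on at least a third of $B(x,\delta)$. Poincaré's inequality therefore gives
$$\int_{B(x,\delta)}u^2\le C\delta^2\int_{B(x,\delta)}|\nabla u|^2=o(\delta^{d+1})\tag{5.3}$$
at almost every $x\in\partial^*E$.

At such a point choose a rational $\nu$ sufficiently close to $\nu_E(x)$. By (5.3) and De Giorgi's blow-up theorem [AFP], every small adapted cube $Q$ with centre $x$ and side $\delta$ satisfies
$$|(E\triangle\{(y-x)\cdot\nu\le0\})\cap Q|<\eta\delta^d,\qquad 2d\int_Qu^2<\eta\delta^{d+1},$$
$$\mathcal H^{d-1}(\partial^*E\cap Q)\ge\tfrac12\delta^{d-1},\qquad\int_{\partial^*E\cap Q}\hat\tau_m(\nu_E)\,d\mathcal H^{d-1}\le(\tau_m(\nu)+\varepsilon)\delta^{d-1}.$$

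Morse's covering theorem [AFP] extracts, from a fine cover by centred cubes of arbitrary orientations, a disjoint family covering almost everything for a given Radon measure. So there are finitely many disjoint such cubes $Q_i$, with sides $\delta_i\le\varepsilon$ and directions $\nu_i$, such that
$$\sum_i\delta_i^{d-1}\le C,\qquad\sum_i\tau_m(\nu_i)\delta_i^{d-1}\ge\operatorname{Per}_{\hat\tau_m}(E)-C\varepsilon.\tag{5.4}$$
Put $Q_i^r=r(x_r+Q_i)$ and $L_i=\delta_ir$. The total volume of the $Q_i$ is at most $C\max\delta_i$. So by Lemma 2.2 we can take the cubes small enough that
$$\mathbf P\Big(\ell\big(\textstyle\bigcup_iQ_i^r\big)\ge\varepsilon'T\Big)\le e^{-(\mathfrak g+1)N}.\tag{5.5}$$
Discard this event from $\mathcal B_r$. For large $r$, every walk in $\mathcal B_r$ satisfies (R1) and $\ell(Q_i^r)\le\eta L_i^{d+1}$ in each cube.

*Step 5: adding the costs.* For each walk, label the cubes as follows.

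- A cube is *skipped* if it contains $X_0$ or $X_T$. At most two cubes are skipped.
- Otherwise it is *rough* if $\beta a|\partial S\cap Q_i^r|>\bar\tau L_i^{d-1}$.
- Otherwise it is *framed*, and its label is a frame given by Lemma 4.3.

There are polynomially many labellings, so we may fix one. Let $\Gamma$ be the closed $\varepsilon$-neighbourhood of $\bigcup Q_i$. On $\mathcal B_r$,
$$e^{-\beta H(S)}\le e^{-\beta aN\pi_r((x_r+\Gamma)^c)}\prod_{i\text{ rough}}e^{-\bar\tau L_i^{d-1}}\prod_{i\text{ framed}}\Phi_i,\tag{5.6}$$
where $\Phi_i$ is evaluated on the list of cores of the walk in cube $i$.

Consider any finite walk from $0$ that ends outside the framed cubes. Define its *skeleton* by deleting the interior positions of all its excursions, and recording the place and cube index of each deletion. Let $\bar p(\mathfrak s)$ be the total weight of the walks, of any length, with skeleton $\mathfrak s$. Under $p/\bar p(\mathfrak s)$ the excursions are independent, with prescribed endpoints. By Lemmas 4.1 and 4.2 and by (3.3),
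$$\sum_{\gamma\text{ with skeleton }\mathfrak s}p(\gamma)\prod_{i\text{ framed}}\Phi_i\le\bar p(\mathfrak s)\prod_{i\text{ framed}}e^{-(\tau_m(\nu_i)-C\varepsilon)L_i^{d-1}}.\tag{5.7}$$

Let $\mathfrak S$ be the set of skeletons of walks in $\mathcal B_r$. An infinite walk has at most one initial segment whose skeleton has a given number of positions. Hence
$$\sum_{\mathfrak s\in\mathfrak S}\bar p(\mathfrak s)\le(T+1)\,\mathbf P(\text{some initial segment has its skeleton in }\mathfrak S).$$
On this event, either the event in (5.5) occurs, or $X_0,\dots,X_T$ shares at least $(1-\varepsilon')T$ positions, counted with multiplicity, with a walk in $\mathcal B_r$. In the second case $\int g_r\,d\mu\ge\mathcal I-4\varepsilon$. By (5.2) and (5.5),
$$\sum_{\mathfrak s\in\mathfrak S}\bar p(\mathfrak s)\le e^{-(\mathcal I-4\varepsilon-o(1))N}.$$
Together with (5.4), (5.6) and (5.7), this gives
$$\mathfrak g\ge\lambda(E)+\operatorname{Per}_{\hat\tau_m}(E)+\beta a\limsup_r\pi_r\big((x_r+\Gamma)^c\big)-C\varepsilon.$$
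Taking $m$ large and $\varepsilon$ small proves (5.1). ∎

## 6. The lower bound

A *polyhedron* will mean a bounded connected open set $U$ whose boundary is a finite union of $(d-1)$-dimensional convex polytopes, its *faces*. We require that the faces have rational normals, meet only along their relative boundaries, and have $U$ on exactly one side. Let $\lambda_D(U)$ be the usual Dirichlet eigenvalue and $\operatorname{Per}(U)$ the Euclidean perimeter.

**Lemma 6.1.** Given $E$ with $\mathcal F(E)<\infty$, $m\ge1$ and $\varepsilon>0$, there is a polyhedron $U$ with
$$\lambda_D(U)+\operatorname{Per}_{\tau_m}(U)\le\mathcal F(E)+\varepsilon.$$

*Proof.* Let $u$ nearly attain $\lambda(E)$, and fix a small $\theta>0$. Let $v$ be the mollification of $\mathbf 1_E$ at scale $\kappa$. It tends to zero at infinity. By Jensen's inequality, $\int\hat\tau_m(-\nabla v)\le\operatorname{Per}_\tau(E)$. Let $\chi$ be a smooth cutoff equal to 0 below $1-\theta$ and to 1 above $1-\theta/2$.

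We claim that $u\chi(v)\to u$ in $H^1$ as $\kappa\to0$. Since $\chi(v)\to\mathbf 1_E$ boundedly and in measure, only the term $u\nabla\chi(v)$ needs attention. Consider the grid cubes of side $\kappa$ on which $\nabla\chi(v)\not\equiv0$. In their threefold enlargements, both $E$ and $E^c$ have density at least $c_\theta$. By relative isoperimetry, the union $\Omega_\kappa$ of these enlargements has volume $O(\kappa)$. By Poincaré's inequality,
$$\int u^2|\nabla\chi(v)|^2\le C_\theta\kappa^{-2}\int_{\Omega_\kappa}u^2\le C_\theta\int_{\Omega_\kappa}|\nabla u|^2\to0.$$

Fix a small $\kappa$. Approximate $(v-\theta)_+$, uniformly and in $W^{1,1}$, by a compactly supported piecewise affine function $\phi$ with gradients in $\mathbb Q^d$. We can arrange that $\phi>1-3\theta$ on the support of $u\chi(v)$, and that
$$\int\hat\tau_m(-\nabla\phi)<\operatorname{Per}_\tau(E)+\theta.$$

The usual lamination lets us replace $\hat\tau_m$ by $\tau_m$ here. Suppose that $\nabla\phi=y=py'+(1-p)y''$ on a piece, with $y',y''$ rational and $0<p<1$. Nearly exhaust the piece by finitely many axis-parallel cubes. On each cube add $\min(\psi,\operatorname{dist}_\infty(\cdot,\text{cube}^c))$, where $\psi\ge0$ is a fine sawtooth with gradients $y'-y$ and $y''-y$. Up to an arbitrarily small error in volume, this produces the gradients $y',y''$ in proportions $p,1-p$. All gradients remain rational and bounded, and $\phi$ changes arbitrarily little. Finitely many iterations realize any decomposition in the definition of $\hat\tau_m$.

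By the coarea formula, there is a level $s\in(0,1-3\theta)$, not a vertex value of $\phi$, with
$$\operatorname{Per}_{\tau_m}(\{\phi>s\})\le\frac{\operatorname{Per}_\tau(E)+\theta}{1-3\theta}.$$
The function $u\chi(v)$ has compact support in $\{\phi>s\}$. Take for $U$ the component of this set with the least eigenvalue. ∎

**Proposition 6.2.** Almost surely, $\liminf N^{-1}\log Z\ge-\mathfrak f$.

*Proof.* Fix $E$, $m\ge10d$ and $\varepsilon\in(0,1)$. Take $U$ from Lemma 6.1, translated so that $0\in U$. For each face normal $\nu$ choose $L=L_\nu\ge m/\varepsilon$, and then a common $k$, so that
$$\mathbb EF_m^k(A_L(0))\le(\tau_m(\nu)+\varepsilon)|A_L(0)|$$
and $F_m^k(A_L(0))$ is bounded. These parameters stay fixed as $r\to\infty$.

*Tiling the faces.* Let $\mathcal E$ be the union of the relative boundaries of the faces of $rU$. For each face, the sites strictly on the inner side of its hyperplane form a half-space $\Pi$ as in Section 3. The plane of depth zero is within distance 1 of that hyperplane. Tile this plane by plates $A_L(o)$. Keep those within distance 1 of the face and at distance at least $K'$ from $\mathcal E$. Here $K'$ is a large constant. It is chosen so that each kept plate is far from all other faces, compared with $k$, $m$ and the diameters of the plates.

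*Filling the interior.* Put
$$\Omega=\{x\in rU:\operatorname{dist}(x,\partial(rU))\ge m/2\}\cup\{x:\operatorname{dist}(x,\mathcal E)\le2K'\}.$$
For large $K'$ this set is connected: away from $\mathcal E$, a path in $rU$ can be pushed into $\Omega$ along the inward normal of the unique nearby face.

Let $B$ be the set of sites within $\ell^\infty$-distance 1 of $\Omega$, which is connected. Put $V=B\cup(rU\cap\mathbb Z^d)$. Every site of $V\setminus B$ lies in the layer of a kept plate. So do all but $O(r^{d-2})$ sites of $\partial V$.

Lemma 2.1 gives a bundle rooted at $0$ that covers $B$ inside $V$. Its length is $O(r^{d+1/2})=o(T)$. Its cost is at most
$$O(r^{d-2})+C\sum_{x\in rU\cap\mathbb Z^d}\max\big(m,\operatorname{dist}(x,\partial(rU))\big)^{-3/2}\le\big(Cm^{-1/2}\operatorname{Per}(U)+o(1)\big)N.$$

*Building the boundary.* For each kept plate $A$, graft a back-and-forth path in $V$ of length at most $Cm$ from $B$ to the root of $A$. These paths cost at most $C\varepsilon\operatorname{Per}(U)N$ in total. Then graft the walks $\gamma_A$ of the length that is optimal for $F_m^k(A)$. Let $S_A$ be an optimal admissible set for $\gamma_A$.

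For the remaining steps, keep the walk in $rU$. By the standard confinement estimate, a consequence of the invariance principle, this has probability at least $e^{-(\lambda_D(U)+o(1))N}$.

Put $S'=V\cup\bigcup_A(S_A\setminus\Pi_A)$, where $\Pi_A$ is the half-space of $A$. Near $A$, this half-space coincides with $rU\cap\mathbb Z^d$. So (M) gives $S'^*\subset R\subset S'$ and
$$H(S')\le\sum_AH_{\operatorname{cyl}A}(S_A)+O(r^{d-2}).$$
By (S),
$$-\log Z\le\sum_AF_m^k(A)+\Big(\lambda_D(U)+C(\varepsilon+m^{-1/2})\operatorname{Per}(U)+o(1)\Big)N.$$

*Averaging over the environment.* Fix a small $\kappa>0$. The same bound holds, uniformly, when $rU$ and the plates are shifted by any $y\in\mathbb Z^d\cap[0,\kappa r]^d$, because the origin stays well inside. By the ergodic theorem, the average of $F_m^k(A+y)$ over $y$ tends almost surely to its expectation. This is uniform over the kept plates, since they lie within $O(r)$ of the origin. So for some $y$,
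$$\sum_AF_m^k(A+y)\le\big(\operatorname{Per}_{\tau_m}(U)+\varepsilon\operatorname{Per}(U)+o(1)\big)N.$$
By (3.2), $\operatorname{Per}(U)\le C(\mathcal F(E)+1)$. Now let $m\to\infty$, $\varepsilon\to0$ and $\mathcal F(E)\to\mathfrak f$ along sequences. ∎

## 7. Proofs of Theorem 1 and Corollary 2

**Part (a).** Apply Proposition 5.1 to the set of all walks. It shows that every subsequential limit of $-N^{-1}\log Z$ is at least $\mathcal F(E)$ for some $E$. By Proposition 6.2, every such limit is at most $\mathfrak f$. This proves (a) and the existence of a minimizer.

**Part (b).** If (b) fails, the exceptional events satisfy the hypothesis of Proposition 5.1 with $\mathfrak g=\mathfrak f$ along a sequence. Then $E$ is a minimizer, and (5.1) becomes
$$\limsup_r\pi_r\big((x_r+\Gamma)^c\big)\le\kappa/(\beta a).\tag{7.1}$$
Enclose $r(x_r+\Gamma)$ in an axis-parallel cube of side $O(r)$, and consider the part of $S$ beyond one of its faces. This part has edge boundary at most $C\kappa N$, because each cut edge can be charged to a site of $\partial S$ farther out on its line. By isoperimetry it has at most $C\kappa^{d/(d-1)}r^d$ sites. Since $\kappa$ is arbitrary, $\bar S_r-x_r\to E$ in $L^1(\mathbb R^d)$. This is a contradiction.

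**Part (c): convexity.** Let $d=2$ and let $E$ be a minimizer. Since $|E|<\infty$, some $u\ge0$ attains $\lambda(E)$.

We use the structure theorem of [ACMM]. Up to null sets, $E$ is a countable disjoint union of sets $E_i$ whose reduced boundaries partition $\partial^*E$, and each $E_i$ lies inside a rectifiable Jordan curve contained in $\partial^*E_i$.

The argument for (5.3) shows that $u$ has zero trace on $\partial^*E$. By the product formula [AFP, Theorem 3.84], $u\mathbf 1_{E_i}\in H^1$, with gradient $\mathbf 1_{E_i}\nabla u$. So $\lambda(E_i)=\lambda(E)$ for some $i$.

Let $U$ be the interior of the convex hull of the corresponding Jordan curve. Since $\tau$ is convex, replacing arcs by chords does not increase $\operatorname{Per}_\tau$. Thus
$$\lambda(U)\le\lambda(E),\qquad\operatorname{Per}_\tau(U)\le\operatorname{Per}_\tau(E_i)\le\operatorname{Per}_\tau(E).$$
By minimality these are all equalities. Hence $E=E_i$, and $u$ is the principal eigenfunction of $U$. That function is positive in $U$, so $E=U$ up to a null set.

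**Part (c): uniqueness.** We argue as in [BP2]. On planar convex bodies, $\operatorname{Per}_\tau$ is additive under Minkowski sums. By the Brunn–Minkowski inequality for $\lambda$, due to Brascamp and Lieb with the equality case in [Co], $\lambda^{-1/2}$ is concave under Minkowski combinations, and strictly so unless the bodies are homothetic.

Since $x\mapsto x^{-2}$ is decreasing and strictly convex, the Minkowski midpoint of two minimizers has smaller $\mathcal F$ unless they are homothetic and have equal eigenvalues. In that case they are translates.

**Part (c): Hausdorff convergence.** Suppose the estimate fails. As in (b), we obtain exceptional walks that satisfy (7.1), with $\bar S_r-x_r\to U_\beta$ in $L^1$. By convexity, every point of $x_r+U_\beta$ is then within $o(1)$ of $S/r$. So $S/r$ must contain a point at distance at least $\varepsilon$ from $x_r+U_\beta$.

Since $S$ is connected, it contains a path of diameter at least $\varepsilon r/4$ inside a half-plane at distance $\varepsilon r/2$ from $r(x_r+U_\beta)$. This path meets at least $\varepsilon r/8$ rows or at least $\varepsilon r/8$ columns. Following each of these in a direction that stays in the half-plane, we reach a site of $\partial S$. For small $\kappa$ this contradicts (7.1). ∎

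**Proof of Corollary 2.** Here $a=b=1$, so (1.1) shows that $\tau_\beta/\beta\to|\cdot|_\infty$ uniformly on the unit circle. By scaling, $\beta^{1/3}U_\beta$ minimizes $\lambda+\operatorname{Per}_{\tau_\beta/\beta}$.

Planar convex bodies with bounded perimeter and bounded eigenvalue form a compact family modulo translations, and both terms are continuous on it. So every limit point minimizes $\lambda+\operatorname{Per}_{|\cdot|_\infty}$.

Since $|\nu|_\infty=\frac12(|\nu_1+\nu_2|+|\nu_1-\nu_2|)$, a convex body has the same $\operatorname{Per}_{|\cdot|_\infty}$ as its circumscribed rectangle with diagonal sides. So the minimizer is such a rectangle, and among these a square is optimal. For $\{|x|_1<\rho\}$ the functional equals $\pi^2/\rho^2+4\rho$, which is least at $\rho^3=\pi^2/2$. ∎
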